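# Scenery reconstruction at every noise level: Unbounded jumps via block statistics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that an i.i.d. coloring of $\mathbb Z$ or $\mathbb Z^2$ can be recovered almost surely from arbitrarily noisy observations along a recurrent random walk. Two colors suffice. The walk may be any recurrent walk with an exponential moment, symmetric or not, and many heavy-tailed walks are covered as well. The proof does not match individual observations to sites. It correlates block sums, as in alignment-free phylogenetics.

## 1. Introduction

We study the *scenery reconstruction* problem when the observations are noisy and the walk can make long jumps.

*Background.* A *scenery* is a coloring of $\mathbb Z^d$. A random walker reports the color of each site it visits, but not its position. The problem, raised by den Hollander and Keane and by Benjamini and Kesten, is to recover the scenery from one such record. The walk must be recurrent, and one can only hope to succeed up to symmetries and for almost every scenery [11]. Den Hollander and Steif [4, Question 7] ask whether reconstruction is possible for an arbitrary recurrent walk and an arbitrary i.i.d. scenery.

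*Noise and jumps.* Classical methods look for times at which the walker crosses a region in a straight line, and read the scenery off the record. Noise corrupts such readings, and unbounded jumps remove the speed limit that identifies a straight crossing. The published results are therefore perturbative. On $\mathbb Z$, Matzinger and Rolles [15] allow errors of sufficiently small probability. Hart, Machado and Matzinger [6] allow unbounded jumps with sufficiently fast exponential decay, for five colors and no noise.

We remove both restrictions, on $\mathbb Z$ and on $\mathbb Z^2$. In particular there is no noise threshold, and the question of den Hollander and Steif has a positive answer for every walk with an exponential moment. We do not treat all recurrent walks.

*A new approach.* Daskalakis and Roch [3] compare sequences related by insertions and deletions without aligning them. They sum centered letters over blocks longer than the typical displacement of a site, and average the products of these sums. We use such products to compare a record with a scenery.

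One block statistic carries too little information, especially in the plane. However, a centered product of two block sums is again a statistic of the record, so the construction can be iterated. Eight iterations give enough statistics to locate the walker in a known scenery. A separate argument shows that this implies reconstruction of an unknown one.

*Related work.* See [4] for a survey. Benjamini and Kesten [1] showed that a given scenery on $\mathbb Z$ or $\mathbb Z^2$ can be distinguished from almost every other. Matzinger [14] reconstructed two-color sceneries along simple random walk on $\mathbb Z$. Bounded jumps were treated by Löwe, Matzinger and Merkl [13] and, for two colors, by Lember and Matzinger (see [10] and [4, Theorem 3.3]). Löwe and Matzinger [12] treated simple random walk on $\mathbb Z^2$ with many colors. Lakrec [9] considered adversarial errors when the steps are also recorded, and van Handel [20] connected noisy reconstruction with nonlinear filtering.

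We borrow several other ideas. Tests for the walker's location are central in the works above. Multilinear statistics play a role similar to ours for planar directed polymers [2]. Section 4.3 uses the mixing argument for Bernoulli crossed products, as in Popa [17], and the Schur–Wielandt method of extracting level sets [21].

### 1.1. Model of observation

**Definition 1.1 (Noisy record).** The scenery $\xi=(\xi(x))_{x\in\mathbb Z^d}$ is i.i.d. with full support on a finite set of at least two colors. The walk $(S_t)$ is independent of $\xi$ and starts at $0$. The support of its step law $p$ generates the group $\mathbb Z^d$. The channel $W$ is a stochastic matrix from the colors to a finite alphabet, with linearly independent rows. Given $\xi$ and $S$, the observations $Y_t$ are independent with laws $W(\xi(S_t),\cdot)$. The *record* is $Y^+=(Y_t)_{t\ge0}$.

For two colors, the condition on $W$ says only that its rows differ, which is clearly necessary. For any number of colors, it allows each observation to be replaced by a uniform color with any probability less than $1$.

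**Definition 1.2 (Reconstruction).** Write $\xi\simeq\xi'$ if $\xi(x)=\xi'(Mx+z)$ for all $x$, where $z\in\mathbb Z^d$ and $M\in GL_d(\mathbb Z)$ preserves $p$. *Reconstruction is possible* if some measurable map $\mathcal A$, depending on the parameters of the model, satisfies $\mathcal A(Y^+)\simeq\xi$ almost surely.

*Notation.* Let $p_t$ be the law of $S_t$, let $\varphi$ be the characteristic function of $p$, and let $P(x,y)=p(y-x)$. Put $\tau_x\xi=\xi(x+\cdot)$. We write $\mathbb P^\xi_x,\mathbb E^\xi_x$ when the scenery is fixed and the walk starts at $x$. Positive constants $c,C$ depend only on the model and may change from line to line.

### 1.2. Main result

*Statement of results.* We begin with light-tailed walks.

**Theorem 1 (Exponential moment).** *If the walk is recurrent and $\mathbb E e^{\epsilon|S_1|}<\infty$ for some $\epsilon>0$, then reconstruction is possible.*

This is a special case of the following.

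**Theorem 2 (Main result).** *Let $d\in\{1,2\}$. Reconstruction is possible under these assumptions:*

- **(A1)** *For some $\alpha\in[d,2]$, $S_n/n^{1/\alpha}$ converges in law to a limit not supported on an affine hyperplane.*
- **(A2)** *Every level set of $\varphi$ has Lebesgue measure zero.*

**Remark 1.3 (The assumptions).** Every centered walk with finite variance satisfies (A1). On $\mathbb Z$, the laws $p(x)\propto|x|^{-1-\alpha}$, $x\neq 0$, with $1\le\alpha<2$ satisfy both assumptions. Assumption (A2) is generic: it holds for all but countably many mixtures of a given $p$ with simple random walk, because level sets of different mixtures overlap in null sets.

*Proof sketch.* There are four steps.

1. *Block statistics.* At time scale $e^J$ we build about $J^4$ statistics, each with signal-to-noise ratio at least of order $1/J$.
2. *Localization.* Forcing the walker to repeat an experiment $J^2$ times from one site costs probability $e^{-CJ^3}$ and averages out the noise. A false match has probability $e^{-cJ^4}$. This gap locates the walker.
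3. *Comparison.* Two sceneries sampled from the posterior predict the unobserved past in the same way. This yields a nonzero bounded operator that commutes with $P$ and intertwines the two colorings.
4. *Rigidity.* For typical sceneries, such an operator must come from an affine map of the lattice.

*Organization.* Steps 1 and 2 occupy Sections 2 and 3, and Steps 3 and 4 occupy Section 4. Section 5 proves the theorems, and Section 6 gives extensions.

## 2. Block statistics

### 2.1. The walk

Assume (A1) and (A2), and put $\gamma=d/\alpha\in[1/2,1]$.

Keep $Y_0$, and keep each later observation independently with probability $\rho\in(0,1)$. The result is the record of a walk with characteristic function
$$\varphi_\rho=\frac{\rho\varphi}{1-(1-\rho)\varphi}.\tag{1}$$
This is an injective function of $\varphi$, and $1-\varphi_\rho\sim(1-\varphi)/\rho$ at $0$. So (A1), (A2) and the symmetries of $p$ are unchanged. Moreover $|\varphi_\rho|<1$ on $[-\pi,\pi]^d\setminus\{0\}$. We perform this thinning once, with $\rho=1/2$, and keep the old notation.

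The limit in (A1) is stable and has a positive continuous density. Standard facts on normal attraction and the local limit theorem [7, Chapters 2 and 4; 19, Section 7] give
$$|\varphi(\theta)|\le e^{-c|\theta|^\alpha},\qquad \max_xp_n(x)\le Cn^{-\gamma},\qquad \min_{|x|\le n^{1/\alpha}}p_n(x)\ge cn^{-\gamma},\tag{2}$$
for $\theta\in[-\pi,\pi]^d$ and large $n$. In particular the walk is irreducible and recurrent. They also give $\mathbb P[|S_1|>r]\le C/r$, whence
$$\mathbb E|S_1|^{3/4}<\infty,\qquad \mathbb P\Big[\max_{t\le n}|S_t|>r\Big]\le Cn^2/r.\tag{3}$$
If $d=2$, the steps have finite variance.

A *window of scale $s$* is a kernel $g=s^{\gamma/2}\sum_uw_up_u$, where $w$ is a probability vector on $[s/2,3s]$. By (2) and Plancherel's identity, for large $s$,
$$\begin{gathered}\|g\|_1=s^{\gamma/2},\qquad \|g\|_\infty\le Cs^{-\gamma/2},\qquad c\le\|g\|_2\le C,\\ |\hat g(\theta)|\le s^{\gamma/2}e^{-cs|\theta|^\alpha},\qquad \|g(\cdot+e)-g\|_2\le C|e|^{1/2}s^{-1/4}.\end{gathered}\tag{4}$$
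The last bound is what lets a block sum ignore small displacements.

### 2.2. Fields

Fix a color, and let $\sigma(x)$ be its indicator at $x$, normalized to have mean $0$ and variance $1$. The monomials $\sigma_A=\prod_{x\in A}\sigma(x)$ are orthonormal. A *field* is a stationary family
$$X(x)=\sum_A\hat X(A)\sigma_{A+x},\qquad |X|:=\sum_A|\hat X(A)|(1+\operatorname{rad}A)^{1/2}<\infty.$$
Here $A$ ranges over nonempty sets of at most $256$ sites, and $\operatorname{rad}A=\max_{a\in A}|a|$. Define
$$K(X,X')=\sum_x\mathbb E[X(0)X'(x)],\qquad \|X\|_*=\sup_{\|u\|_2=1}\Big\|\sum_xu(x)X(x)\Big\|_2 .$$
Thus $\|X\|_*^2$ is the maximum of the spectral density of $X$, and $K(X,X)$ is its value at $0$. It follows that
$$|K(X,X')|\le\|X\|_*\|X'\|_*,\qquad \|X\|_*\le|X|,\qquad \|X\|_*^2\le\sum_x|\mathbb E X(0)X(x)|.$$
For a kernel $f$, put $(fX)(x)=\sum_zf(z)X(x+z)$. Then $\|fX\|_*\le\|\hat f\|_\infty\|X\|_*$. Applying a probability kernel to either argument leaves $K$ unchanged.

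The *reduced field* $\bar X$ is obtained by replacing each $A$ with the translate whose lexicographically least point is $0$. By orthonormality,
$$\mathbb E[\bar X(x)\bar X'(y)]=K(X,X')\,\mathbf 1_{x=y}.\tag{5}$$

For fields of degree at most $128$, let $\Phi(X,X',f)$ be the product $X\cdot(fX')$ minus its mean.

**Lemma 2.1 (Products of fields).** *For monomials, $\|\Phi(\sigma_A,\sigma_{A'},f)\|_*\le C\|f\|_2$, uniformly in $A$ and $A'$. For fields $X_1,\dots,X_4$ with $K_{ij}=K(X_i,X_j)$, and windows $g,g'$,*
$$\begin{aligned}&\mathbb E\big[\Phi(\bar X_1,\bar X_2,g)(0)\,\Phi(\bar X_3,\bar X_4,g')(x)\big]\\&\qquad=K_{13}K_{24}\langle g,g'\rangle\mathbf 1_{x=0}+K_{14}K_{23}\,g(x)g'(-x)+\varepsilon(x),\end{aligned}$$
*where $\sum_x|\varepsilon(x)|\le C\|g\|_\infty\|g'\|_\infty\prod_i|X_i|$.*

*Proof.* Suppose $\sigma_{A+x}\sigma_{A'+y}$ and $\sigma_{A+x'}\sigma_{A'+y'}$ are correlated. Then one of the last two sets meets one of the first two, and each of the four sets meets another. Given $(x,y)$, this leaves at most $C$ choices of $(x',y')$. The covariance matrix of these bounded variables therefore has bounded operator norm, which proves the first claim.

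For the second, write the covariance of two products as two pairings plus a fourth cumulant. By (5), the pairings give the displayed terms. The cumulant of four monomials vanishes unless their intersection graph is connected. With the first monomial fixed, this leaves at most $C$ positions for the others. Summing over monomials bounds $\varepsilon$. ∎

We use hypercontractivity in the following form [16, Chapter 10]: a polynomial of bounded degree in the $\sigma(x)$ has $L^q$ norm at most $C_q$ times its $L^2$ norm.

**Lemma 2.2 (Sums along the walk).** *For a field $X$, $q\ge2$ and $n\ge2$,*
$$\Big\|\sum_{t<n}X(S_t)\Big\|_q\le C_q\|X\|_*\,n^{1-\gamma/2}\sqrt{\log n}.$$

*Proof.* Let $\ell(x)$ count the visits to $x$ before time $n$. Conditioning on the walk and using hypercontractivity bounds the left side by $C_q\|X\|_*\|\sum_x\ell(x)^2\|_{q/2}^{1/2}$. Now
$$\sum_x\ell(x)^2\le2\sum_{t<n}\#\{u\in[t,t+n):S_u=S_t\}.$$
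By the Markov property, the $k$th moment of each summand is at most $k!(\sum_{u<n}p_u(0))^k$. By (2), $\sum_{u<n}p_u(0)\le Cn^{1-\gamma}\log n$. Minkowski's inequality finishes the proof. ∎

### 2.3. Iterating the block product

Since the rows of $W$ are linearly independent, there is a function $\chi_t$ of $Y_t$ with $\mathbb E[\chi_t\mid\xi,S]=\sigma(S_t)$.

A *statistic* of span $k$ is a multilinear polynomial $F$ in $\chi_0,\dots,\chi_k$, of degree at most $256$, with $\mathbb EF=0$. Its *size* is the larger of $k+1$ and the sum of the absolute values of its coefficients. We write $F^{(t)}$ for $F$ evaluated from time $t$, and $h_F(x)=\mathbb E^\xi_xF$.

Averaging over the noise replaces each $\chi_t$ in $F$ by $\sigma(S_t)$. Expanding in monomials for each path, we obtain
$$\mathbb E^\xi_x[F;S_k=x+e]=\sum_Am_F(e,A)\sigma_{A+x},\tag{6}$$
where $A=\varnothing$ is allowed. If $F$ has size at most $\kappa$, then (3) gives
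$$\sum_{e,A}|m_F(e,A)|(1+|e|+\operatorname{rad}A)^{1/2}\le C\kappa^2.\tag{7}$$
In particular, $h_F$ is a field with $|h_F|\le C\kappa^2$.

**Definition 2.3 ($J$-family).** Statistics $F_1,\dots,F_m$ of common span $k$ form a *$J$-family* if the following hold, with constants independent of the large parameter $J$.

- **(F1)** The sizes are at most $\kappa=e^{C\sqrt J}$, and $m\le J^C$.
- **(F2)** The matrix $K_{ab}=K(h_{F_a},h_{F_b})$ has its eigenvalues in $[c,C]$.
- **(F3)** $\|\sum_{t<n}F_a^{(t)}\|_q\le C_q\sqrt J\,n^{1-\gamma/2}$ for all $q\ge2$ and $e^J\le n\le e^{2J}$.
- **(F4)** If $d=2$, then $\mathbb E[F_aS_k]=0$.

The single statistic $\chi_0$ is a $J$-family for every large $J$. Indeed, the variables $\chi_t-\sigma(S_t)$ are bounded martingale differences, so (F3) follows from Lemma 2.2.

We call a quantity *negligible* if it is $O(e^{-cJ})$. This property survives multiplication by any fixed power of $\kappa$.

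**Lemma 2.4 (Doubling).** *From a $J$-family with $m$ members, of degree at most $128$, one can construct a $J^2$-family with $\Theta(Jm^2)$ members, of at most twice the degree.*

*Proof.* Let $s$ run through the integers $\lceil e^J\rceil\lambda^i\le e^{2J}$, $i\geq 0$, where $\lambda$ is a large integer constant. There are $\Theta(J)$ such scales. Let $R_{abs}$ be
$$s^{\gamma/2-2}\Big(\sum_{t=s}^{2s-1}F_a^{(t)}\Big)\Big(\sum_{u=3s}^{4s-1}F_b^{(u)}\Big)$$
minus its mean. The two factors involve disjoint times, so this is a statistic. Put $G_{abs}=R_{abs}+R_{bas}$ for $a\le b$. Each has span less than $5s$ and size at most $e^{CJ}$, which gives (F1) for $J^2$.

*Conditional means.* Write $h_a=h_{F_a}$, and define the windows
$$g_{s,t}=s^{\gamma/2-1}\sum_{u=3s}^{4s-1}p_{u-t-k}.$$
By the Markov property and (6), $h_{R_{abs}}$ is the average over $t\in[s,2s)$ of $p_t$ applied to
$$x\mapsto\sum_{e,A}m_{F_a}(e,A)\,\sigma_{A+x}\,(g_{s,t}h_b)(x+e),\tag{8}$$
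minus its mean. We claim that, up to an error negligible in $\|\cdot\|_*$,
$$h_{R_{abs}}=\frac1s\sum_{t=s}^{2s-1}p_t\,\Phi(\bar h_a,\bar h_b,g_{s,t}).\tag{9}$$

First consider the terms with $A=\varnothing$. The kernel $m_{F_a}(\cdot,\varnothing)$ has Fourier transform $\mathbb E[F_a(e^{i\theta\cdot S_k}-1)]$. Its modulus is at most $\kappa^C|\theta|^{3d/4}$, by (3) if $d=1$, and by (F4) and finite variance if $d=2$. By (4), these terms contribute at most $\kappa^Cs^{-\gamma/4}$.

For $A\ne\varnothing$, expand $h_b$ in monomials $\sigma_{A'}$. Write $A=A_0+v$ and $A'=A_0'+v'$ with $A_0,A_0'$ reduced. Apart from its coefficient, the corresponding centered term of (8) is
$$\Phi\big(\sigma_{A_0},\sigma_{A'_0},g_{s,t}(\cdot-e-v'+v)\big)(x+v).$$
Removing the shift of the window costs $C|e+v'-v|^{1/2}s^{-1/4}$, by Lemma 2.1 and (4). After applying $p_t$, replacing $x+v$ by $x$ costs
$$C\sup_\theta|e^{i\theta\cdot v}-1||\varphi(\theta)|^t\le C|v|^{1/2}s^{-1/4}.$$
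Summing these errors with (7) proves (9). Lemma 2.1 now gives
$$\|h_{G_{abs}}\|_*\le C.\tag{10}$$

*Property (F2).* Let $g_s$ be the average of the $g_{s,t}$ over $t$. By (9) and Lemma 2.1, up to a negligible error,
$$K(h_{G_{abs}},h_{G_{a'b's'}})=2\,(K_{aa'}K_{bb'}+K_{ab'}K_{ba'})\sum_xg_s(x)\big(g_{s'}(x)+g_{s'}(-x)\big).$$
This is a tensor product of two matrices. The first is the Gram matrix, for the form $K\otimes K$, of the orthogonal vectors $e_a\otimes e_b+e_b\otimes e_a$ with $a\le b$. Its eigenvalues lie between positive constants.

By (4), the second matrix has diagonal entries in $[c,C]$, and its entry for $s<s'$ is at most $2\|g_s\|_1\|g_{s'}\|_\infty\le C(s/s')^{\gamma/2}$. For large $\lambda$ it is uniformly diagonally dominant. The dimension is polynomial in $J$, so the errors are negligible in operator norm. This proves (F2).

*Property (F3).* Let $G=G_{abs}$ and $e^{J^2}\le n\le e^{2J^2}$. Hölder's inequality and (F3) for the original family give $\|G\|_q\le C_qJs^{-\gamma/2}$. Along each residue class of $t$ modulo $5s$, the variables $G^{(t)}-h_G(S_t)$ are martingale differences. Burkholder's inequality in each class gives
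$$\Big\|\sum_{t<n}\big(G^{(t)}-h_G(S_t)\big)\Big\|_q\le C_q\sqrt{ns}\,Js^{-\gamma/2}\le C_qJn^{1-\gamma/2},$$
since $\gamma\le1$ and $s\le n$. By (10) and Lemma 2.2, the same bound holds for $\sum_{t<n}h_G(S_t)$. This is (F3) for $J^2$.

*Property (F4).* Give the new statistics a common span $k'$. If $d=2$, divide them into triples and discard any remainder. Replace each triple by a linear combination, with unit coefficient vector, in the kernel of $G\mapsto\mathbb E[GS_{k'}]\in\mathbb R^2$. This preserves (F1)–(F3). ∎

Start from $\chi_0$ with a large integer parameter $j$. After $i$ doublings the parameter is $J=j^{2^i}$, and by induction there are $\Theta(J^{i/2})$ statistics. Taking $i=8$, we obtain **a $J$-family with $\Theta(J^4)$ members for every large $J=j^{256}$**.

## 3. Locating the walker

### 3.1. The test

Regard this family as a vector $F$, with vector of fields $h$. Let $n=\lceil e^J\rceil$ and
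$$V=n^{\gamma/2-1}\sum_{t=n}^{2n-1}F^{(t)}.$$
Then $V$ depends on times before $3n$, and $\mathbb E|V|^2\le CJ^5$ by (F3). Also $\mathbb E_0^\xi V=(gh)(0)$ for a window $g$ of scale $n$.

Obtain $\tilde h$ from $\bar h$ by deleting the monomials of radius greater than $r=\lceil n^{1/100}\rceil$. Define
$$H(\xi)=\sum_{|z|\le n^3}g(z)\tilde h(z).$$
This depends only on sites within distance $2n^3$ of the origin. By (3), (4) and (7), reducing $h$, deleting monomials and truncating $g$ each cause a negligible $L^2$ error. So $\mathbb E|H-\mathbb E^\xi_0V|^2$ is negligible.

Put $N=J^2$, $\Delta=3n+n^7$ and $\bar V=N^{-1}\sum_{i<N}V^{(i\Delta)}$. The record *matches $\xi$ at $(t,x)$* if
$$\langle\bar V^{(t)},H(\tau_x\xi)\rangle>c_0J^2|\bar V^{(t)}|,$$
where $c_0$ is a small constant.

Call the first $N\Delta$ steps a *success* if the record matches at $(0,0)$ and, for each $i<N$, the walk is at $0$ at time $i\Delta$ and stays within distance $n^3$ for the next $3n$ steps.

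**Lemma 3.1 (True matches).** *For $c_0$ small enough, a success has probability at least $e^{-CJ^3}$.*

*Proof.* First compute $\bar V$ from $N$ independent noisy walks of length $3n$, started at $0$ in the same scenery. Then $\mathbb E|\bar V-H|^2\le CJ^3$.

By (F2), (5) and hypercontractivity, $\mathbb E|H|^2\ge cJ^4$ and $\mathbb E|H|^4\le CJ^8$. The Paley–Zygmund inequality gives $|H|\ge c_1J^2$ with probability at least $c$. By Markov's inequality and (3), we may also require that $|\bar V-H|\le|H|/3$ and that all $N$ walks stay within distance $n^3$. On this event $\langle\bar V,H\rangle\ge|\bar V||H|/2$, so the test is passed with $c_0=c_1/3$.

For a single walk, we must also return to $0$ in exactly $n^7$ steps after each piece. By (2), each return has probability at least $cn^{-7}$, uniformly over the allowed endpoints. A success thus has probability at least $c(cn^{-7})^N\ge e^{-CJ^3}$. ∎

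**Lemma 3.2 (False matches).** *For every unit vector $v$, $\ \mathbb P[\langle v,H\rangle>c_0J^2]\le Ce^{-cJ^4}$.*

*Proof.* The variables $\langle v,\tilde h(z)\rangle$ are centered and orthogonal in $z$, with variance at most $C$ by (F2). Tile $\mathbb Z^d$ by cubes of side $3r$, and sort the cubes into $2^d$ classes by parity. Within a class, the contributions of the cubes to $\langle v,H\rangle$ are independent. Their total variance is at most $C\|g\|_2^2\le C$, and each is bounded by $r^2\kappa^C\|g\|_\infty\le n^{-1/5}$. Apply Bernstein's inequality to each class. ∎

### 3.2. Combining the scales

For $J=i^{256}$, put $L_i=\lceil\exp(J^{7/2})\rceil$. Let $M_i(\xi)$ be the set of records that match $\xi$, with parameter $J$, at some $(t,x)$ with $0\le t\le L_i$ and $|x|\le L_i^3$. For $j$ at least a large constant $j_0$, put
$$E_j(\xi)=\bigcap_{i\ge j}M_i(\xi).$$

**Lemma 3.3 (Localization).** *As $j\to\infty$, $\mathbb P[Y^+\in E_j(\xi)]\to1$. For each $j\geq j_0$,*
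$$\mathbb E\sum_y\mathbb P^\xi_y[E_j(\xi)]<\infty.$$

*Proof.* Write $L=L_i$, and note that $N\Delta=L^{o(1)}$. Run $\lfloor L^{1/10}\rfloor$ trials of length $N\Delta$, starting at consecutive multiples of $\lfloor\sqrt L\rfloor$. Define the success of each trial relative to its starting time and site. By (2), the probability that two starting sites are within distance $4n^3$ is at most $CL^{1/5}n^6L^{-1/4}$.

Otherwise, given the walk, the successes depend on disjoint parts of the scenery and of the noise. They are then conditionally independent, and the conditional probability of each is a function of the increments in that trial. These increments are independent across trials. So the probability that the sites are separated and all trials fail is at most
$$(1-e^{-CJ^3})^{\lfloor L^{1/10}\rfloor}\le1/L.$$
Together with (3), this gives $\mathbb P[Y^+\notin M_i(\xi)]\le CL_i^{-1/30}$. Summing over $i\ge j$ proves the first claim.

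For the second, let $i\ge j$ and consider starting points with $L_i^{10}\le|y|<L_{i+1}^{10}$. The probability of entering the ball of radius $2L^3$ by time $2L$, summed over these $y$, is at most
$$\sum_{t\le2L}\ \sum_{|z|\le2L^3}\mathbb P[|S_t|\ge L^{10}/2]\le C/L.$$
Given a path that avoids the ball, the record up to time $2L$ is independent of the scenery in the ball. Lemma 3.2 then bounds the probability of $M_i(\xi)$ by $CL^7e^{-cJ^4}$.

These starting points therefore contribute at most $C/L_i+CL_{i+1}^{20}L_i^7e^{-cJ^4}$. This is summable in $i$, since $\log L_{i+1}=O(J^{7/2})$. Only finitely many starting points remain. ∎

**Lemma 3.4 (An anchor).**

1. *For almost every $\xi$, the measure $\sum_x\mathbb P^\xi_x$ on records is $\sigma$-finite.*
2. *There is a measurable $\mathbb Z^d$-valued map $Z$, defined almost surely at $(\xi,Y^+)$, such that $Z(\tau_x\xi,Y^+)=Z(\xi,Y^+)-x$ for all $x$.*

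*Proof.* Almost surely, the countably many sets $E_j(\tau_x\xi)$ have finite measure, and their union has probability one under every $\mathbb P^\xi_x$. This proves the first claim.

By stationarity of $\xi$, the expected size of $\{z:Y^+\in E_j(\tau_z\xi)\}$ is the finite sum in Lemma 3.3. Almost surely this set is nonempty for some $j\ge j_0$. Take the least such $j$, and let $Z$ be the lexicographically least point of the set. ∎

The reversed walk, with step law $p(-\cdot)$, satisfies the same assumptions. So Lemma 3.4 also applies to its record laws, which we denote by $\check{\mathbb P}^\xi_x$.

## 4. Comparing two sceneries

### 4.1. Predicting the past

Extend the walk and the observations to all $t\in\mathbb Z$. Put $Y^-=(Y_{-1},Y_{-2},\dots)$, $Y=(Y^-,Y^+)$ and $\xi_t=\tau_{S_t}\xi$. The process $(\xi_t,Y_t)$ is stationary. Define the anchored scenery
$$\eta=\tau_{Z(\xi,Y^+)}\xi.$$

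**Lemma 4.1 (Prediction).** *Given $Y^+$, the past $Y^-$ is independent of $\eta$. Almost surely, the conditional law $\pi$ of $Y^-$ given $Y^+$ equals $\sum_x\mu(x)\check{\mathbb P}^\xi_x$ for some probability vector $\mu$.*

*Proof.* Let $I$ denote mutual information and $\operatorname{Ent}$ entropy. Put $a_n=I(Y_{[0,n]};\xi_n)$. Since $\xi_n$ is independent of $S$,
$$a_n\le I(Y_{[0,n]};\xi_n\mid S)\le C\,\mathbb E\,\#\{S_0,\dots,S_n\}=o(n),$$
where the last step is recurrence.

By Lemma 3.4, $\eta$ is a function of $(\xi_n,Y^+)$ for every $n$. Given $\xi_n$, the observations after time $n$ are independent of the earlier ones. Hence, for fixed $b$,
$$\begin{aligned}I(Y_{[-b,-1]};\eta\mid Y^+)&\le \operatorname{Ent}(Y_{[-b,-1]}\mid Y_{[0,n]})-\operatorname{Ent}(Y_{[-b,-1]}\mid Y_{[0,n]},\xi_n)\\&=a_{n+b}-a_n .\end{aligned}$$
The right side has lower limit $0$, which proves the independence.

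The law of $Y^-$ given $(\xi,Y^+)$ is $\sum_xp(-x)\check{\mathbb P}_x^\xi$. Given $(\eta,Y^+)$, the scenery $\xi$ is one of the countably many translates of $\eta$. The law of $Y^-$ given $(\eta,Y^+)$ is therefore a mixture of the $\check{\mathbb P}^\xi_x$. By the independence, this law is $\pi$. ∎

From now on, $\xi'$ is a conditionally independent copy of $\xi$ given $Y$.

**Lemma 4.2 (Invariance).** *Let $\Psi(\xi,\xi')$ be bounded, Borel, and invariant under translations of $\xi'$. Then $\mathbb E\Psi(\tau_x\xi,\xi')=\mathbb E\Psi(\xi,\xi')$ for all $x$.*

*Proof.* Let $\nu_y$ be the law of $\xi$ given $Y=y$, and let $Ty$ be the time shift of $y$. For almost every $y$, the law of $\xi_1$ given $Y=y$ is $\nu_{Ty}$. Since $\xi_1$ is a translate of $\xi$, the measures $\nu_y$ and $\nu_{Ty}$ then agree on translation-invariant sets. Thus
$$f(\zeta,y)=\int\Psi(\zeta,\cdot)\,d\nu_y$$
satisfies $f(\zeta,Ty)=f(\zeta,y)$ for all $\zeta$, outside one null set of $y$. For almost every $\xi$, that set is null under every two-sided law $\mathbb P^\xi_x$.

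For fixed $\xi$, the chain $(S_t,Y_t)$ is irreducible and recurrent. The shift is therefore ergodic for its invariant path measure $\sum_x\mathbb P^\xi_x$ [5]. So $\mathbb E^\xi_xf(\zeta,Y)$ does not depend on $x$, whatever $\zeta$ is. Consequently
$$\mathbb E\Psi(\tau_x\xi,\xi')=\mathbb E\,\mathbb E^\xi_0f(\tau_x\xi,Y)=\mathbb E\,\mathbb E_0^{\tau_x\xi}f(\tau_x\xi,Y)=\mathbb E\Psi(\xi,\xi').\qquad∎$$

### 4.2. An intertwining operator

For a color $a$, let $\Pi_a$ and $\Pi'_a$ be the projections of $\ell^2=\ell^2(\mathbb Z^d;\mathbb C)$ onto the sites of color $a$ in $\xi$ and in $\xi'$. An *intertwiner* is a bounded operator $U$ such that
$$UP=PU,\qquad UP^*=P^*U,\qquad U\Pi_a=\Pi_a'U\quad\text{for all }a.$$

We use two facts about von Neumann algebras. The sum of two orthogonal finite projections is finite, and a finite algebra has a faithful center-valued trace [8, Theorems 6.3.8 and 8.2.8].

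**Lemma 4.3 (Existence).** *Almost surely there is a nonzero intertwiner.*

*Proof.* Let $\mathcal G\subset\ell^2\oplus\ell^2$ be the closure of
$$\Big\{(u,u')\in\ell^1\oplus\ell^1:\ \sum_xu(x)\check{\mathbb P}^\xi_x=\sum_xu'(x)\check{\mathbb P}^{\xi'}_x\Big\},$$
and let $Q$ be the orthogonal projection onto $\mathcal G$.

Every tensor power of $W$ has linearly independent rows. So the defining identity is equivalent to the same identity for noiseless records. Restricting to records that begin with $a$ shows that $\Pi_a\oplus\Pi'_a$ preserves $\mathcal G$. Being self-adjoint, it commutes with $Q$. Dropping the first letter shows that $R=P\oplus P$ preserves $\mathcal G$.

*$Q$ commutes with $R$.* Let $\mathcal M$ consist of the bounded measurable maps from pairs $(\xi,\xi')$ to operators on $\ell^2\oplus\ell^2$ that are equivariant under separate translations of the two lattices. We identify maps that agree almost everywhere for a mixture, with positive weights, of all translates of the law of $(\xi,\xi')$. This is a von Neumann algebra, being the fixed-point algebra of a group action.

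It contains $R$ and $Q$. Indeed, $Q$ is equivariant by definition. It is measurable because each set $\{\operatorname{dist}(v,\mathcal G)<t\}$ is the projection of a Borel set.

Let $e_1,e_2$ be the two coordinate projections. An element $B$ of $e_1\mathcal Me_1$ is invariant under translations of $\xi'$, so Lemma 4.2 gives
$$\mathbb E\sum_x|B(x,0)|^2=\mathbb E\sum_x|B(0,x)|^2,$$
and shows that this quantity vanishes only for $B=0$. Thus $B\mapsto\mathbb EB(0,0)$ is a faithful trace on $e_1\mathcal Me_1$, and $e_1$ is finite. By symmetry so is $e_2$. Hence $\mathcal M$ has a faithful center-valued trace $\operatorname{Tr}$.

Since $R$ is normal and $RQ=QRQ$,
$$\operatorname{Tr}(QRR^*Q)=\operatorname{Tr}(QR^*RQ)=\operatorname{Tr}(QR^*QRQ)=\operatorname{Tr}(QRQR^*Q).$$
It follows that $QR(1-Q)=0$. So $Q$ commutes with $R$ and $R^*$, and its block $U=e_2Qe_1$ is an intertwiner.

*$U$ is nonzero.* By Lemma 4.1, the same law $\pi$ is a mixture for $\xi$ and for $\xi'$. The two weight vectors give $(\mu,\mu')\in\mathcal G$. By Lemma 3.4(1), there is an event $E$ with $\pi(E)>0$ such that
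$$v(x)=\check{\mathbb P}^\xi_x[E]\qquad\text{and}\qquad v'(x)=\check{\mathbb P}^{\xi'}_x[E]$$
are both summable. The vector $(v,-v')$ is orthogonal to $\mathcal G$. If $U$ were $0$, then $\mathcal G$ would contain $(\mu,0)$. This contradicts $\langle\mu,v\rangle=\pi(E)>0$. ∎

### 4.3. Rigidity

We now work with a single scenery. Let $\mathcal R$ be the von Neumann algebra of bounded, translation-equivariant random operators $b=b(\xi)$ on $\ell^2$. It has the faithful normal trace $\operatorname{tr}b=\mathbb Eb(0,0)$ and the norm $\|b\|_2=(\operatorname{tr}b^*b)^{1/2}$.

Call $b$ *local* if it has finite range and each entry depends on finitely many sites. Local operators are $\|\cdot\|_2$-dense. So weak convergence of a bounded sequence can be checked by testing each entry against functions of finitely many sites.

Let $D$ be multiplication by $\sigma$, and let $\mathcal N\subset\mathcal R$ be the von Neumann algebra generated by $P$ and $D$. Let $\Gamma$ be the finite set on which $p$ attains its maximum over $\mathbb Z^d\setminus\{0\}$.

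**Lemma 4.4 (Diagonal elements).** *For every prime $m$, the algebra $\mathcal N$ contains multiplication by*
$$z_m(x)=\sum_{s\in\Gamma}\sigma(x+ms).$$

*Proof. Averaging.* We first show that $b\in\mathcal N$ implies $\mathbb Eb\in\mathcal N$. By (A2), there is a Borel function $\psi$ such that $\psi\circ\varphi$ is uniformly distributed on the unit circle under normalized Lebesgue measure. The operators $u_n=\psi(P)^n\in\mathcal N$ are unitary convolutions with orthonormal kernels. In particular, each entry of $u_n$ tends to $0$.

Suppose $b$ is local and $\mathbb Eb=0$. When an entry of $u_nbu_n^*$ is tested against a function of finitely many sites, only a fixed finite set of entries of $b$ contributes. So $u_nbu_n^*\to0$ weakly. By $\|\cdot\|_2$-approximation, this holds for every $b\in\mathcal R$ with $\mathbb Eb=0$. For general $b$, the convolution $\mathbb Eb$ commutes with $u_n$, so $u_nbu_n^*\to\mathbb Eb$. The claim follows.

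*Finite-range kernels.* Let $f,g,k\in\mathcal N$ be convolutions with real summable kernels, and let $\odot$ denote the entrywise product. Expanding the fourth moment of $\sigma$ into pairings and a cumulant gives
$$\mathbb E[DfDg^*DkD]=f\odot g\odot k+f(0,0)k(0,0)\,g^*+\beta I$$
for a scalar $\beta$. Hence $f\odot g\odot k\in\mathcal N$. In particular, we may apply any odd polynomial entrywise to such a kernel and remain in $\mathcal N$.

Define $A_n(x,y)=\mathbf 1\{y-x\in n\Gamma\}$. Divide $P-p(0)I$ by its largest entry. The odd entrywise powers of this kernel converge in $\ell^1$ to that of $A_1$, so $A_1\in\mathcal N$.

For prime $n$, the multinomial theorem gives $A_1^n\equiv A_n\pmod n$ entrywise. The entries of $A_1^n$ take finitely many nonnegative values, so an odd interpolating polynomial maps $A_1^n$ to $A_n$. Thus $A_n\in\mathcal N$.

*Extracting a diagonal.* For prime $n$, put $v_n=A_nDA_n^*\in\mathcal N$. These operators are local and uniformly bounded, and the diagonal of $v_n$ is $z_n$. Fix $m,x,y$. The $(x,y)$ entry of $v_nv_mv_n$ is
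$$\sum_{s_1,\dots,s_4\in\Gamma}\sigma(x+ns_1)\;v_m\big(x+n(s_1-s_2),\,y+n(s_3-s_4)\big)\;\sigma(y+ns_3).$$
Test this against a fixed function of finitely many sites, with $n$ large.

The middle factor vanishes unless $s_1-s_2=s_3-s_4$. Since $0\notin\Gamma$, neither the middle factor nor the test function then depends on the sites $x+ns_1$ and $y+ns_3$. These two sites must therefore coincide, which forces $x=y$, $s_1=s_3$ and $s_2=s_4$.

The middle factor is now $z_m(x+n(s_1-s_2))$. It is centered, and it is independent of the test function unless $s_1=s_2$. Thus $v_nv_mv_n$ converges weakly, along the primes, to multiplication by $|\Gamma|z_m$. ∎

The next fact is known for Cayley graphs [18]. We include the short proof.

**Lemma 4.5 (Symmetries are affine).** *A bijection $\psi$ of $\mathbb Z^d$ with $p(\psi(y)-\psi(x))=p(y-x)$ for all $x,y$ is affine.*

*Proof.* Choose $\epsilon>0$ so that the finite set $\Lambda=\{s\ne0:p(s)+p(-s)\ge\epsilon\}$ generates $\mathbb Z^d$. Then $\psi$ is an automorphism of the Cayley graph of $\Lambda$, and in particular it is Lipschitz.

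A point $s\in\Lambda$ is extreme in the convex hull of $\Lambda$ exactly when, for every $n$, there is only one $n$-step path from $0$ to $ns$. Also, a path that is the only one of its length between its endpoints has all its steps equal. So, for extreme $s$, we have $\psi(x+ns)=\psi(x)+ns'$ for all $n\geq 0$, with $s'$ extreme. The Lipschitz bound shows that $s'$ does not depend on $x$.

The same holds for $\psi^{-1}$, so $\psi$ also preserves the graph with the extreme steps removed. Repeating the argument, $\psi(x+s)-\psi(x)$ is independent of $x$ for every $s\in\Lambda$. ∎

**Lemma 4.6 (Rigidity).** *There is a set $\Omega_0$ of sceneries, of probability one, such that any $\xi,\xi'\in\Omega_0$ with a nonzero intertwiner satisfy $\xi\simeq\xi'$.*

*Proof.* Fix a prime $m$. By Lemma 4.4 and Kaplansky's density theorem [8, Theorem 5.3.5], there are polynomials $b_i$ in $P,P^*,D$ with uniformly bounded operator norms and $\sum_i\|b_i-z_m\|_2<\infty$. Thus $b_i(\xi)\to z_m(\xi)$ strongly, for almost every $\xi$.

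For $x\ne y$, the variables $z_m(x),z_m(y)$ are i.i.d. and nonconstant as $m$ runs through a sufficiently sparse sequence of primes. So, almost surely, the sequences $(z_m(x))_m$ are distinct for distinct $x$. Let $\Omega_0$ be the set on which this holds and the strong convergence holds for every $m$.

Let $U\ne0$ be an intertwiner for $\xi,\xi'\in\Omega_0$. It intertwines every polynomial in $P,P^*,D$, and therefore every $z_m$. So $U(y,x)\ne0$ implies that $z_m(x)$ computed in $\xi$ equals $z_m(y)$ computed in $\xi'$, for all $m$. Each row and each column of $U$ thus has at most one nonzero entry.

The operators $U^*U$ and $UU^*$ are then diagonal and commute with $P$. By irreducibility they are nonzero scalars. Hence $U\delta_x=c_x\delta_{\psi(x)}$ for a bijection $\psi$, with $|c_x|$ constant. The relations $U\Pi_a=\Pi_a'U$ give $\xi'\circ\psi=\xi$. Taking absolute values in $UP=PU$ gives $p(\psi(y)-\psi(x))=p(y-x)$. Lemma 4.5 completes the proof. ∎

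## 5. Putting it all together

*Proof of Theorem 2.* Let $\xi'$ be a conditionally independent copy of $\xi$ given $Y$. Both sceneries have the i.i.d. law, so both lie in $\Omega_0$ almost surely. Lemmas 4.3 and 4.6 give $\xi\simeq\xi'$ almost surely.

Their anchored versions $\eta$ and $\eta'$ are therefore equivalent. They are conditionally i.i.d. given $Y$, and by Lemma 4.1 their conditional law depends only on $Y^+$. Consequently, a sample from the law of $\eta$ given $Y^+$ is almost surely equivalent to $\xi$.

This procedure uses independent randomness, for the thinning in Section 2.1 and for the final sample. By Fubini's theorem, some fixed value of that randomness also succeeds with probability one. This defines $\mathcal A$. ∎

*Proof of Theorem 1.* A recurrent walk that generates $\mathbb Z^d$ has $d\le2$ [19, Section 8], and its mean is zero by the law of large numbers. The central limit theorem gives (A1) with $\alpha=2$. The exponential moment makes $\varphi$ real-analytic. Since $\varphi$ is not constant, (A2) holds. ∎

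## 6. Extensions

*Missing observations.* Suppose each observation is also deleted independently with any fixed probability less than $1$, without marking the gap. Apart from a translation of the starting point, what remains is the record of the walk in (1). That walk has the same symmetries and satisfies (A1) and (A2), so both theorems still hold.

*Continuous noise.* The observations may take values in any measurable space, provided the measures $W(a,\cdot)$ are linearly independent. In that case the vectors $(W(a,E))_a$ span the whole space as $E$ varies. Finitely many events already span it, and the partition they generate gives a finite channel as in Definition 1.1.

This covers additive Gaussian noise of any variance. Van Handel's filtering counterexample [20, Theorem 2.1] assumes small noise only in order to apply [15], so it holds at every noise level.

## 7. Concluding remarks

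We have shown that neither noise nor long jumps prevent scenery reconstruction under (A1) and (A2). The two assumptions have separate roles. The first is used to locate the walker. The second is used only in the averaging step of Lemma 4.4, and we do not know whether it can be dropped. Our procedure is also not quantitative. How many noisy observations are needed to recover a ball of a given radius, and can this be done efficiently?

## References

[1] I. Benjamini and H. Kesten (1996). Distinguishing sceneries by observing the scenery along a random walk path. *J. Anal. Math.* 69, 97–135.

[2] Q. Berger and H. Lacoin (2017). The high-temperature behavior for the directed polymer in dimension 1+2. *Ann. Inst. Henri Poincaré Probab. Stat.* 53, 430–450.

[3] C. Daskalakis and S. Roch (2013). Alignment-free phylogenetic reconstruction: Sample complexity via a branching process analysis. *Ann. Appl. Probab.* 23, 693–721.

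[4] F. den Hollander and J. E. Steif (2006). Random walk in random scenery: A survey of some recent results. *IMS Lecture Notes Monogr. Ser.* 48, 53–65.

[5] T. E. Harris and H. Robbins (1953). Ergodic theory of Markov chains admitting an infinite invariant measure. *Proc. Natl. Acad. Sci. USA* 39, 860–864.

[6] A. Hart, F. Machado and H. Matzinger (2011). Information recovery from observations by a random walk having jump distribution with exponential tails. arXiv:1110.6853.

[7] I. A. Ibragimov and Yu. V. Linnik (1971). *Independent and Stationary Sequences of Random Variables.* Wolters-Noordhoff.

[8] R. V. Kadison and J. R. Ringrose (1983, 1986). *Fundamentals of the Theory of Operator Algebras*, I and II. Academic Press.

[9] T. Lakrec (2019). Scenery reconstruction for random walk on random scenery systems. arXiv:1909.07470.

[10] J. Lember and H. Matzinger (2008). Information recovery from a randomly mixed up message-text. *Electron. J. Probab.* 13, 396–466.

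[11] E. Lindenstrauss (1999). Indistinguishable sceneries. *Random Structures Algorithms* 14, 71–86.

[12] M. Löwe and H. Matzinger (2002). Scenery reconstruction in two dimensions with many colors. *Ann. Appl. Probab.* 12, 1322–1347.

[13] M. Löwe, H. Matzinger and F. Merkl (2004). Reconstructing a multicolor random scenery seen along a random walk path with bounded jumps. *Electron. J. Probab.* 9, 436–507.

[14] H. Matzinger (2005). Reconstructing a two-color scenery by observing it along a simple random walk path. *Ann. Appl. Probab.* 15, 778–819.

[15] H. Matzinger and S. W. W. Rolles (2003). Reconstructing a random scenery observed with random errors along a random walk path. *Probab. Theory Related Fields* 125, 539–577.

[16] R. O'Donnell (2014). *Analysis of Boolean Functions.* Cambridge University Press.

[17] S. Popa (2006). Strong rigidity of II₁ factors arising from malleable actions of w-rigid groups, I. *Invent. Math.* 165, 369–408.

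[18] A. A. Ryabchenko (2007). Isomorphisms of Cayley graphs of a free abelian group. *Siberian Math. J.* 48, 919–922.

[19] F. Spitzer (1976). *Principles of Random Walk*, 2nd ed. Springer.

[20] R. van Handel (2010). On the exchange of intersection and supremum of σ-fields in filtering theory. arXiv:1009.0507.

[21] H. Wielandt (1964). *Finite Permutation Groups.* Academic Press.
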